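\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{main}{Main Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\renewcommand{\labelenumi}{\textup{(\roman{enumi})}}
\newcommand{\fs}{\mathcal F}
\newcommand{\F}{\mathbb F}
\newcommand{\V}{\mathbb V}
\newcommand{\Mo}{M^\circ}
\newcommand{\Bb}{\overline B}
\newcommand{\Eb}{\overline E}
\newcommand{\Qb}{\overline Q}
\newcommand{\nsg}{\trianglelefteq}
\newcommand{\gen}[1]{\langle #1\rangle}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Out}{\mathrm{Out}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\UT}{\mathrm{UT}}
\newcommand{\SL}{\mathrm{SL}}

\begin{document}
\title{Fusion Systems on Sylow $2$-subgroups of Groups of Lie Type in Characteristic $2$}
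\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a finite simple group of Lie type in characteristic $2$ and of rank at least $5$. We show that no saturated fusion system on a Sylow $2$-subgroup of $G$ is exotic, and that those with trivial $2$-core come from almost simple groups with socle $G$. The field is unrestricted, and the second statement fails in rank $4$.
\end{abstract}
\maketitle

\section{Introduction}

Parker and Semeraro conjectured that, outside a limited range of exceptions, a Sylow $p$-subgroup of a group of Lie type in characteristic $p$ carries no exotic fusion system \cite[Conjecture 2]{PS}. We prove this at the prime $2$ for all types of rank at least $5$ and all fields. In rank $2$, van Beek treated $\mathrm G_2(q)$ and $\mathrm{PSU}_4(q)$ in \cite{vB1} and completed the remaining families in \cite{vB2}. In higher rank, the results known to us at the prime $2$ concern groups of order at most $2^{10}$ \cite{OV,AOV,Ten}. For finite groups, the closest precedent is McBride's work on Sylow $2$-subgroups of type $A_n(q)$ with $n\ge8$ and $q\ge4$ \cite{McB}.

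\begin{main}
Let $G$ be a finite simple group of Lie type in characteristic $2$ with twisted rank $n\ge5$, and let $\fs$ be a saturated fusion system on $S\in\mathrm{Syl}_2(G)$.
\begin{enumerate}
\item Every essential subgroup of $\fs$ is the unipotent radical of one of the $n$ minimal parabolic subgroups of $G$ over $N_G(S)$.
\item $\fs$ is the $2$-fusion category of a finite group.
\item $O_2(\fs)=1$ if and only if all $n$ of these radicals are essential. In that case $\fs\cong\fs_S(G^*)$, where $G\le G^*\le\Aut(G)$ and $|G^*:G|$ is odd.
\end{enumerate}
\end{main}

In particular, every reduced fusion system on $S$ is isomorphic to $\fs_S(G)$. The bound on the rank is optimal: $\mathrm{PSL}_5(2)$ shares its Sylow $2$-subgroup with $\mathrm M_{24}$ and $\mathrm{He}$, and the three fusion systems are distinct \cite{OV}. We do not classify the systems in ranks $3$ and $4$, and we do not consider odd primes.

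The proof has two parts. Sections 2--4 develop the tools, and Sections 5--7 find the essential subgroups. A list of all centric radical subgroups, as made in \cite{vB1}, is impractical in unbounded rank, and over $\F_2$ there is no torus to exploit. Instead we take an elementary abelian normal subgroup $A$ of $S$ not contained in the essential subgroup $E$, and study the action on $A$ of a conjugate of $A\cap E$. Lemma \ref{ab} controls this action on the whole of $A$, and not only on $N_A(E)$. This is special to the prime $2$.

In Sections 8 and 9 we identify $\fs$. Building-theoretic recognition theorems have been used before for groups and fusion systems \cite{MSW,Ono}. Here we have no ambient group, so we construct one from the linking system, adapting the local approach of Tits \cite{Ti81,RT}.

We use neither the classification of finite simple groups nor a $\mathcal K$-group hypothesis. Notation follows \cite{AKO} for fusion systems and \cite{GLS} for groups of Lie type. Modules are written additively.

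\section{Preliminaries: Groups with a Strongly Embedded Subgroup}

In this section $S$ is any finite $2$-group.

\begin{definition}
Let $E<S$ and $T=N_S(E)$. A \emph{candidate} is a pair $(E,M)$, where $M$ is a finite group with $T\in\mathrm{Syl}_2(M)$ and $E\nsg M$, such that $T$ lies in a unique maximal subgroup $H$ of $M$, $T\cap H^g=E$ for all $g\in M\setminus H$, and $\Mo:=O^2(M)$ does not centralize $E$.
\end{definition}

\begin{lemma}\label{basic}
Let $(E,M)$ be a candidate.
\begin{enumerate}
\item If $E$ normalizes $R\le S$ and $R\cap T\le E$, then $R\le E$.
\item A normal subgroup of $M$ either contains $\Mo$, or lies in $H$ and meets $T$ inside $E$.
\item If $z\in Z(T)\setminus Z(M)$ and $g\in M\setminus H$, then $z\in E$ and $C_S(z^g)=E$.
\item $\Omega:=\Omega_1(T/E)$ is elementary abelian, and $M=\Mo E$ if $|\Omega|>2$. If $M_1\le M$, $M_1\not\le H$ and $E<M_1\cap T$, then $M_1/E$ has one class of involutions.
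\item If $N\le\Omega_1(Z(E))$ is normal in $M$ and $[N,\Mo]\ne1$, then $|[N,t]|\ge|\Omega|$ for $1\ne t\in\Omega$.
\item If $N\le E$ is normal in $S$ and in $M$, and $[E,\Mo]\not\le N$, then $(E/N,M/N)$ is a candidate in $S/N$.
\end{enumerate}
\end{lemma}
\begin{proof}
In (i), $N_{RE}(E)=E$. For (ii), if $N\nsg M$ then $NT=M$ or $N\le H\cap H^g$. In (iii), $z\in E$ by (ii) and $C_M(z)\le H$, so $C_T(z^g)=E$ and (i) applies. As $H/E$ is strongly embedded in $M/E$, (iv) follows from \cite{Ben}, and (v) is \cite[Lemma 1.7]{OV} applied to $M/C_M(N)$. Part (vi) is clear.
\end{proof}

The next lemma is a form of a standard argument from the amalgam method; compare the $L$-lemma of \cite{PPS}.

\begin{lemma}\label{L}
Let $(E,M)$ be a candidate, $A\nsg S$ with $A\not\le E$, and $N\nsg M$ with $\Phi(A)\le N\le E$. Put $A_0=A\cap E$ and $A_1=A\cap T$. Choose $L\le M$ minimal subject to $A_1E\le L\not\le H$, choose $g\in L\setminus H$, and put
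\[B=A_0^gN,\qquad D=A_0N\cap B,\qquad Y=A_0B,\qquad \Bb=B/D.\]
\begin{enumerate}
\item $O^2(L)\not\le H$, and $L=\gen{x,A_1^g}E$ for all $x\in L\setminus H^g$.
\item $D,Y\nsg L$, $[A_0,B]\le D$, and $O^2(L)$ centralizes $E/Y$ and $D/N$.
\item For $a\in A_1\setminus E$, the map $b\mapsto[a,b]$ induces an $E$-isomorphism $\Bb\to A_0N/D$.
\end{enumerate}
\end{lemma}
\begin{proof}
A Sylow $2$-subgroup of $L$ containing $A_1$ lies in $H$. This and minimality give (i). In particular $L=\gen{A_1,A_1^g}E$. Both $A_1$ and $A_1^g$ centralize $E/Y$ and $D/N$, and $A_0N,B\nsg E$, so (ii) holds. Suppose $b\in B$ and $[a,b]\in D$. Then $a$ and $A_1^g$ fix $bD$, so the $L$-conjugates of $bD$ are its $E$-conjugates. Thus $b^g\in B$, whence $b\in A_0N\cap B=D$. Comparing orders gives (iii).
\end{proof}

\begin{lemma}\label{ab}
In Lemma \ref{L}, let $A$ be elementary abelian, $N=1$ and $a\in A_1\setminus E$.
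\begin{enumerate}
\item $\Bb\ne1$ acts freely on $a$, $A_0=D+(a^B-a)$, and $[A_0,B]=[a,B,B]\le D\le C_A(B)$.
\item If $1\ne y\in C_{\Bb}(E)$, then $A_0=\{x\in A:[x,y]\in D\}$.
\item $[A,B]\le A_0$ and $|A:A_0|\le|\Bb|=|A_0:D|$.
\item Call $x+A_0$ \emph{singular} if $[x,b]\in D$ for some $1\ne b\in\Bb$. The number of singular cosets is odd.
\end{enumerate}
\end{lemma}
\begin{proof}
If $B=D$, then $O^2(L)$ centralizes $E$, contrary to Lemma \ref{basic}(ii). The rest of (i) is Lemma \ref{L}. The set in (ii) is an $E$-invariant subgroup meeting $T$ in $A_0$, so Lemma \ref{basic}(i) applies.

Suppose that $F:=C_{A/A_0}(B)\ne A/A_0$, and take $x\in A$ whose image lies outside $F$ and is $E$-fixed modulo $F$. Then $b\mapsto[x,b]$ is a non-zero $E$-homomorphism $B\to F$. Its image contains a non-zero $E$-fixed vector, so $a':=[x,b]\in A_1\setminus E$ for some $b\in B$. As $b^2=1$, $b$ centralizes $a'$. Hence $b\in D$ and $a'=0$, which is absurd. So $[A,B]\le A_0$, and by (ii) the map $x\mapsto[x,y]$ embeds $A/A_0$ in $A_0/D$.

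Finally, $E$ permutes the singular cosets, and by Lemma \ref{L}(iii) it fixes only the zero coset.
\end{proof}

When we \emph{apply Lemma \ref{ab} to $A$} we adopt its notation, and $y$ denotes a non-trivial element of $C_{\Bb}(E)$ unless stated otherwise. We combine parity arguments with the Chevalley--Warning theorem: over a finite field of characteristic $2$, polynomials whose degrees sum to less than the number of variables have an even number of common zeros.

\section{Sylow $2$-subgroups of Groups of Lie Type}

Let $q$ be a power of $2$. As $B_n(q)\cong C_n(q)$, the types to be considered are
\[A_n,\quad C_n,\quad {}^2\!A_{2n-1},\quad {}^2\!A_{2n},\quad D_n,\quad {}^2\!D_{n+1},\quad E_6,\quad E_7,\quad E_8.\]
Let $\Pi=\{\alpha_1,\dots,\alpha_n\}$ be the simple relative roots, ordered as usual. Write $X_\nu$ for the root groups of $S$, and $\nu>\beta$ if $\nu-\beta$ is a non-zero sum of simple roots. For $K\subseteq\Pi$ we have $S=U_K\rtimes S_K$, where $U_K$ is the unipotent radical and $S_K$ lies in the Levi subgroup. Thus the groups $U_\alpha$, $\alpha\in\Pi$, are those in the Main Theorem. Put $Q_i=U_{\Pi\setminus\{\alpha_i\}}$. Unproved statements in this section follow from the commutator formulas \cite[Theorems 1.12.1 and 2.4.5]{GLS}.

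Following Malcev \cite{Mal}, we order the positive roots by a generic positive linear functional, and call the least root involved in $1\ne x\in S$ its \emph{leading root}.

\subsection{The special subgroup}
In types $A$, $D$, ${}^2\!D$ and $E$, let $\theta$ be the highest root, $Z=X_\theta=Z(S)$, and $Q=\gen{X_\nu:(\nu,\theta)>0}$. Then $\Phi(Q)=Z$, $C_S(Q/Z)=Q$, and commutation is a non-degenerate $\F_q$-form on $Q/Z$. In the orthogonal types $Q=Q_2$ and $Q/Z=\F_q^2\otimes V'$ for an orthogonal space $V'$.

Let $0\ne a\in Q/Z$ lie in a long root group $X_\beta$. Call $\nu$ \emph{tangent} if $\nu-\beta$ is a root. The tangent space $\mathcal T_a$ at $a$ to the cone of long root vectors is spanned by $X_\beta$ and the tangent root groups. The orbit $a^S$ is parametrized by its coordinates at the tangent roots $\nu>\beta$, and every minimal root in the support of $a^s-a$ is tangent. If long root vectors $a,a'$ are not orthogonal, then $\mathcal T_a\cap\mathcal T_{a'}=0$.

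\subsection{Modules of forms}\label{forms}
Let $G$ be symplectic, unitary or orthogonal. Put $k=\F_{q^2}$ in the unitary case and $k=\F_q$ otherwise. Let $V$ be an $S$-invariant maximal totally isotropic subspace of the natural module, totally singular in type $D_n$. It has dimension $m=n$, except that $m=n+1$ in type ${}^2\!D_{n+1}$. There are two choices for $V$ in type $D_n$ and $q+1$ in type ${}^2\!D_{n+1}$. Let $V_i=\gen{v_1,\dots,v_i}$ be the $S$-invariant flag, and let $\ell\in V^*$ be the $v_m$-coordinate.

Let $A$ be the group of elements of $S$ centralizing $V^\perp$. It is elementary abelian and normal in $S$, and $S/C_S(A)=\UT(V)$. We have $C_S(A)=A$, except in type ${}^2\!A_{2n}$, where $\Omega_1(C_S(A))=A$ and $S/A\cong\UT_{n+1}(k)$. As a module, $A$ consists of the symmetric, Hermitian or alternating forms on $V^*$ in types $C$, ${}^2\!A$ and $D$ respectively. In type ${}^2\!D$, after scaling $\ell$, it consists of the symmetric forms $x$ with
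\[x(\phi,\phi)=x(\phi,\ell)^2\quad(\phi\in V^*),\qquad x(\ell,\ell)=0.\]
In that case $x\mapsto x+x(\ell)\otimes x(\ell)$ is an equivariant bijection onto the alternating forms, and we use it to compute centralizers.

Write $u\cdot v=u\otimes\bar v+v\otimes\bar u$ and $u^2=u\otimes\bar u$. Root elements of $A$ have rank at most $2$. For $C\le V$ put
\[A(C)=\{x\in A:x(C^\perp,V^*)=0\},\qquad A[C]=\{x\in A:x(C^\perp,C^\perp)=0\},\]
and let $R=A[V_1]$ be the first row. We identify $1+f\in\UT(V)$ with $f$, so that $u\otimes\psi$ denotes a transvection. Every element of $[A,u\otimes\psi]$ has rank at most $2$, and
\begin{equation}\label{tv}
v_1\cdot u\in[A,u\otimes\psi],\qquad v_1\cdot\ker\psi\le[A,v_1\otimes\psi],
\end{equation}
where $\ker\psi$ is replaced by $\ker\psi\cap V_{m-1}$ in type ${}^2\!D$. An involution $y$ with $\dim[V,y]=r$ satisfies
\begin{equation}\label{rk}
|[A,y]|=q^{r(m-r)},\quad q^{2r(m-r)},\quad q^{r(m-r-1)}
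\end{equation}
in the symplectic, unitary and orthogonal cases respectively.

\begin{lemma}\label{J}
Every elementary abelian subgroup of $S$ of order $|A|$ is normal in $S$.
\end{lemma}
\begin{proof}
Let $A^*\ne A$ be such a subgroup. Its image $F\ne1$ in $\UT(V)$ satisfies $|F|\ge|A:C_A(F)|$. The leading roots of $F$ commute, so no index occurs among them both as a row and as a column. Suppose they occupy $\sigma$ columns, with $\rho_s\le m-\sigma$ in column $s$. Then $|F|\le|k|^{\sum\rho_s}$.

For such a column $s$, no element of $C_A(F)$ has leading term $v_s^2$ or $v_s\cdot v_i$, unless $\rho_s=1$ and $i$ is the corresponding row. Hence
\[\log_{|k|}|A:C_A(F)|\ge\tbinom\sigma2+\sigma(m-\sigma)-\#\{s:\rho_s=1\},\]
strictly so if $G$ is not orthogonal. As $m\ge5$, $G$ is orthogonal, $\sigma=1$ and $\rho_s=m-1$. Taking the roots of the last column to be greatest, we see that $F$ is the last column.

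Now $A^*/A(V_{m-1})\le V_{m-1}\otimes\F_q^2$ is the graph of a map $f$ with $v\wedge f(v')=v'\wedge f(v)$. So $f$ is scalar and $A^*\nsg S$.
\end{proof}

\section{Fusion Systems}

A saturated fusion system is generated by the automizers of $S$ and of its essential subgroups \cite[Theorem I.3.5]{AKO}. Let $E$ be essential, and take a model of $N_\fs(E)$ \cite[Theorem I.4.9]{AKO}. It has a subgroup $H_0\ge N_S(E)$ which is strongly embedded modulo $E$. If $M$ is minimal subject to $N_S(E)\le M\not\le H_0$, then $(E,M)$ is a candidate. So part (i) of the Main Theorem will follow if every candidate has $E=U_\alpha$ for some $\alpha\in\Pi$.

By \cite{Che,GL}, $\fs$ has a centric linking system $\mathcal L$. For $\fs$-centric $O\nsg S$, the group $\Aut_{\mathcal L}(O)$ is a model of $N_\fs(O)$. For $O\le O'$ of this kind, restriction embeds $N_{\Aut_{\mathcal L}(O')}(O)$ in $\Aut_{\mathcal L}(O)$, compatibly with chains of inclusions. We also need the following theorem of Henke \cite{Hen}, in the form given in \cite{vB2}.

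\begin{theorem}\label{henke}
Let $E$ be essential, and let $\V$ be an $\Aut_\fs(E)$-invariant elementary abelian section of $E$ with $C_S(\V)=E$. If $\V$ is an FF-module, then $\Gamma=O^{2'}(\Out_\fs(E))$ induces some $\SL_2(2^e)$ on $\V$, with kernel of odd order, and $\V/C_\V(O^2(\Gamma))$ is a natural module.
\end{theorem}

Until the end of Section 7, $(E,M)$ is a candidate in $S$. A \emph{corner} is a root $\beta$ maximal subject to $X_\beta\not\le E$. Then $X_\beta\le T$.

\begin{lemma}\label{Q}
In types $A$, $D$, ${}^2\!D$ and $E$, if $Z\le Z(M)$ then $Q\le E$. This holds also in type $A_4$.
\end{lemma}
\begin{proof}
Suppose not. Apply Lemma \ref{ab} in $S/Z$ to $A=Q/Z$, with $a\in X_\beta$ for a corner $\beta$. Let $I\le A_0$ be spanned by the $X_\nu$ with $\nu>\beta$.

We claim that $a^B$ spans a totally isotropic subspace. If $\beta$ is short, this holds even for $a^S$. So let $\beta$ be long, and suppose that $a^b$ is not orthogonal to $a$. Then $D\cap\mathcal T_a\le\mathcal T_a\cap\mathcal T_{a^b}=0$, so $|\Bb|=|A_0:D|\ge|I\cap\mathcal T_a|=|a^S|$. Thus $a^B=a^S$, $I\le[A,B]$ and $D\le[A,B]^\perp\le I^\perp$.

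Also $\theta-\beta>\beta$. Choose a simple root $\mu$ in the support of $\theta-2\beta$ with $(\mu,\beta)<0$. Then $\nu=\theta-\beta-\mu$ is a non-tangent root with $\beta<\nu<\theta-\beta$. For $0\ne e\in X_\nu$, Lemma \ref{ab}(i) gives $a^{b'}-a=e+d$ with $b'\in B$ and $d\in I^\perp$. No root in the support of $d$ lies below $\theta-\beta$, so $\nu$ is minimal in the support of $a^{b'}-a$. This contradiction proves the claim.

Therefore $[a,B]$ is orthogonal to itself and to $D$, hence to $A_0$. Using the trace form over $\F_2$,
\[|\Bb|\le|[a,B]|\le|A_0^\perp|=|A:A_0|\le|\Bb|.\]
So $a^B-a=[a,B]=A_0^\perp$ meets $D$ trivially. Hence $[A_0,B]=0$, $A_0=C_A(y)$ and $a^B=a+[A,y]$.

In the orthogonal types, $a^S$ consists of pure tensors and has fewer than $|V'|$ elements. If $y$ moves the factor $\F_q^2$, then $|[A,y]|=|V'|$. Otherwise $[A,y]=\F_q^2\otimes[V',y]$ with $\dim[V',y]\ge2$. Both are impossible.

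In types $A$ and $E$, let $\mu$ be the leading root of $y$ modulo $Q$, and normalize so that $(\beta,\beta)=2$. Whenever $\nu$ and $\nu+\mu$ are roots of $A$, the latter is a leading root of $[A,y]$, so $(\nu+\mu,\beta)=1$. Applying this to $\nu$ and to $\theta-\nu-\mu$ gives $(\mu,\beta)=1$. Applying it to $\beta-\mu$ now gives $(\beta,\beta)=1$, a contradiction.
\end{proof}

\section{Essential Subgroups in Type $A_n$}

Here $S=\UT_d(q)$ with $d\ge5$; the case $d=5$ is needed in Section 6. We write $X_{ij}=\gen{v_i\otimes f_j}$, $V_i=\gen{v_1,\dots,v_i}$ and $W_j=\gen{f_j,\dots,f_d}$. For $i<j$, the rectangle $V_i\otimes W_j$ is elementary abelian and normal in $S$.

For a corner $\beta$ we have $X_\beta\cap E=1$. Indeed, if $a\in X_\beta\setminus E$ and $0\ne\lambda a\in E$, then Lemma \ref{ab}(i) gives $\lambda[a,B]\le[a,B,B]$, which is impossible on taking $\F_q$-spans.

\begin{lemma}\label{int}
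If there is a corner $(i,j)$ with $1<i$ and $j<d$, then $E=U_\alpha$ for some $\alpha\in\Pi$.
\end{lemma}
\begin{proof}
Apply Lemma \ref{ab} to $A=V_{j-1}\otimes W_j$, with $a\in X_{ij}$. Let $V'$ and $W'$ be the $\F_qB$-modules generated by $v_i$ and $f_j$. The other root groups of $V_i\otimes W_j$ lie in $A_0$, so $[V_i\otimes W_j,B]\le V'\otimes W'$. If $V'\ne V_i$, then $B$ centralizes $W_j$. But then $W'\ne W_j$, so $B$ also centralizes $V_i$, which is absurd. By symmetry, $[V_i,B]=V_{i-1}$ and $[W_j,B]=W_{j+1}$.

Thus $v_1\otimes W_{j+1}\le D$. This group is normal in $M=\gen{T,L}$, and $\Mo$ centralizes it by Lemma \ref{basic}(ii). On the other hand $\Mo$ does not centralize $v_1\otimes W_j$, for then that group would be normal in $M$ and centralized by $A_1^g\ge B$. So $M$ determines $j$, and likewise $i$. Moreover $Z\le Z(M)$, so $Q\le E$ by Lemma \ref{Q}. Hence $(i,j)$ is the only corner, and it suffices to show that $j=i+1$.

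Suppose $j>i+1$. By symmetry we may assume $i\ge\dim W_j$. Let $F\le\Bb$ be the centralizer of both $W_j$ and $V_{j-1}/V_1$. If $F\ne1$, choose $y\in F$. It is a transvection on $V_{j-1}$ moving $v_i$, so it fixes some $v\in V_{j-1}\setminus V_i$. Then $v\otimes f_j\in A_0$, although $[v\otimes f_j,B]\not\le V_i\otimes W_j$.

So $F=1$. As the first row of $S$ normalizes $B$, it follows that $B$ centralizes $V_{j-1}/V_1$. Therefore $i=\dim W_j=2$, and $\Bb$ is faithful on $W_j$. Now $|A:C_A(B)|\le|\Bb|^2\le q^2$, whereas $|[A,y]|=q^{d-2}$, a contradiction.
\end{proof}

\begin{lemma}\label{edge}
Suppose all corners lie in the first row or last column. Then every corner is $(1,2)$ or $(d-1,d)$.
\end{lemma}
\begin{proof}
By Lemma \ref{Q}, $Z\not\le Z(M)$, so $Z\not\le D$ in every application of Lemma \ref{ab}. By symmetry, suppose $(1,j)$ is a corner with $j\ge3$. Let $(i,d)$ be the corner in the last column, if there is one, and let $a,a'$ be corresponding root elements.

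Suppose $i<j$, and apply Lemma \ref{ab} to $A=V_i\otimes W_j$. Then $[A_0,B]=[a,B,B]=[a',B,B]\le Z\cap D$ contains no non-zero $\F_q$-subspace. So $B$ centralizes $V_{i-1}$ and $W_{j+1}$, and $[A_0,B]=0$. Consequently
\[0=[v_i\otimes f_j,b,b']=[v_i,b]\otimes[f_j,b']+[v_i,b']\otimes[f_j,b]\qquad(b,b'\in B).\]
Since $\Bb$ acts freely on $v_i$ and on $f_j$, this forces $|\Bb|\le q$. Then $|A:C_A(B)|\le q$, which is impossible. Hence $i\ge j$, if $i$ exists.

Now apply Lemma \ref{ab} to $A=V_{j-1}\otimes W_j$. We have $V_{j-1}\otimes W_{j+1}\le A_0$, and $[A_0,B]$ lies in the first row. So $B$ centralizes $W_{j+1}$. Then $[A_0,B]=[a,B,B]=0$, and $B$ centralizes $V_{j-1}$. Thus, as $E$-modules,
\[A_0=V_{j-1}\otimes W_{j+1}=[a,B]\oplus D.\]
As $B$ has exponent $2$, also $B\le A^+:=V_j\otimes W_{j+1}$. By Lemma \ref{basic}(iii), $B$ contains an element with centralizer $E$. So $A^+\le E$ and $i\ne j$.

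Suppose there is no corner $(j+1,d)$. Then row $j+1$ of $S$, say $X$, lies in $E$. The group $A_{00}:=V_{j-1}\otimes W_{j+2}=[A_0,X]$ equals $[a,B,X]\oplus[D,X]$. So $\V:=A_0/(A_{00}+D)$ is isomorphic to $[a,B]/([a,B]\cap A_{00})$, and $1<|\V|\le q$.

For $x\in A$ and $b\in B$, the image of $[x,b]$ in $\V$ depends on $b$ only through its $(j,j+1)$-entry, and this entry takes $|\V|$ values. Fix $b$ for which it is non-zero. Then $x\mapsto[x,b]$ is an $E$-invariant map $A\to\V$, and by Lemma \ref{L}(iii) its kernel meets $T$ in $A_0$. So $q^{j-1}=|A:A_0|\le q$, a contradiction.

Hence $i=j+1$. Let $\phi$ be the $v_j$-coordinate on $V_j$ and $\phi'$ the $f_{j+1}$-coordinate on $W_{j+1}$. Put $V^\circ=C_{V_{j-1}}(E)$ and $W^\circ=C_{W_{j+2}}(E)$. The pairs of transvections $(u\otimes\phi,f\otimes\phi')$, with $u\in V^\circ$ and $f\in W^\circ$, centralize $E/A^+$. So they form an elementary abelian subgroup $F\le T$. Put $N=\gen{Z^M}\le Z(E)\le A^+$. Such a pair sends $x\in N$ to
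\[x+u\otimes\phi(x)+\phi'(x)\otimes f+\phi\phi'(x)\,u\otimes f.\]
We show that $V^\circ=V_1$ and $v_1\notin[V_{j-1},E]$. These are incompatible, since the second makes $V_1$ a proper direct summand of $V_{j-1}$.

Suppose $\phi\phi'(x)\ne0$ for a conjugate $x$ of some $z\in Z$. Then $F\cap E=1$, and Lemma \ref{basic}(v) gives $|V^\circ||W^\circ|\le|[N,a]|\le q|W^\circ|$. So $V^\circ=V_1$. Also $x\notin\Phi(E)$, so $z\notin\Phi(E)$ and $v_1\notin[V_{j-1},E]$.

Suppose instead that $\phi\phi'(N)=0$, and take $x\in N$ with $C_S(x)=E$. Then $\phi(x)$ and $\phi'(x)$ are non-zero, so $|F\cap E|\le q$. Since $|[N,a]|\le|W^\circ|$, we again get $V^\circ=V_1$, and similarly $W^\circ=\gen{f_d}$. The pair $e$ with $u=\phi'(x)$ and $f=\phi(x)$ lies in $E$, and
\[V_{j-1}\otimes f_d=[A_0,e]=[a,B,e]\oplus[D,e]\]
as $E$-modules. The first summand lies in $Z$, and it is non-zero as $Z\not\le D$. So $v_1\notin[V_{j-1},E]$.
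\end{proof}

\begin{proposition}\label{typeA}
For $d\ge5$, every candidate in $\UT_d(q)$ has $E=U_\alpha$ for some $\alpha\in\Pi$.
\end{proposition}
\begin{proof}
By Lemmas \ref{int} and \ref{edge}, we may assume that the set of corners is $K=\{(1,2),(d-1,d)\}$. If $E=U_K$, then $x_{12}(1)$ and $x_{12}(1)x_{d-1,d}(1)$ have commutators of different orders on $E/\Phi(E)$, contrary to Lemma \ref{basic}(iv). Otherwise some element of $E$ has both corner entries non-zero, so $Z$ is a term of the lower central series of $E$. Then $Z\le Z(M)$ by Lemma \ref{basic}(ii), contrary to Lemma \ref{Q}.
\end{proof}

\section{Essential Subgroups in the Other Classical Types}

We use the notation of \S\ref{forms}. In Lemmas \ref{nondeg}--\ref{finish} we assume $A\not\le E$ and apply Lemma \ref{ab} to $A$.

\begin{lemma}\label{nondeg}
$R\le E$, $D=C_A(B)$ and $A_0=\{x\in A:[x,B,B]=0\}$. In the orthogonal types, $Q\le E$.
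\end{lemma}
\begin{proof}
If $R\not\le E$, take $a\in R$. Then
\[|[A,y]|=|A:A_0|\,|[A_0,y]|\le|\Bb|\,|[a,B,B]|\le|[a,B]|\le|v_1\cdot V_{m-1}|.\]
The last order is $q^{2m-3}$ in the unitary case and $q^{m-2}$ otherwise. By \eqref{rk}, $G$ is orthogonal, $y=u\otimes\psi$ is a transvection and $|[a,B]|=q^{m-2}$. As $y$ moves $a$, we have $u\notin V_1$. Now $B$ centralizes $C_A(y)$ modulo $R$, so it centralizes $\Lambda^2(\ker\psi/V_1)$ and $u\wedge(V/V_1)$. Hence $[V,B]\le\gen{u,v_1}$ and $|[a,B]|\le q$, a contradiction.

So $R\le A_0$, and $v_1\cdot[V,B]=[R,B]\le D$. If $C_A(B)>D$, choose $y$ with $[a,y]\in C_A(B)$. Then $[A_0,y]=0$, so $y$ centralizes $R$. This forces $G$ to be non-unitary and $y=v_1\otimes\psi$, with $[V,B]\le\ker\psi$ as $B$ is abelian. By \eqref{tv} and Lemma \ref{ab}(ii), $v_1\cdot[V,B]\le[A,y]\cap D=0$. So $\Bb\le\Hom(V,V_1)$. Since $\Bb$ acts freely on a form of rank at most $2$, $|\Bb|\le q^2$. But $|A:A_0|=|[A,y]|\ge q^3$.

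Thus $D=C_A(B)$, and Lemma \ref{ab} gives the description of $A_0$. Finally $Z(S)\le D$, so $Z(S)\le Z(M)$ and Lemma \ref{Q} applies.
\end{proof}

From now on $a\in X_\beta$ for a corner $\beta$, and $P=a(V^*)\le V$, so that $\dim P\le2$. In the orthogonal types, $\Qb=\Hom(V/V_2,V_2)$ is the image of $Q$ in $\UT(V)$, and it normalizes $\Bb$.

\begin{lemma}\label{quad}
$[V,B,B]=0$. In the orthogonal types, $[V_2,B]=0$.
\end{lemma}
\begin{proof}
As $[R,B,B]=0$, we have $[V,B,B]\le V_1$, and $[V,B,B]=0$ in the unitary case.

Let $G$ be symplectic. There is an equivariant epimorphism $A\to V$ with $u^2\mapsto u$ and $u\cdot v\mapsto0$. Since $[A,B,B]=[a,B,B]$, we may assume $a=u^2$ with $u\in\gen{v_i}$, and it suffices to show $[V_{i-1},B]=0$. Let $w\in V_{i-1}$, and let $\phi=[\psi,b]$ with $\psi\in V^*$ and $b\in B$. As $w^2\in A_0$, we have $x:=w^2+u^2+u'^2\in D$ for some $u'\in u^B$. Since $b$ fixes $x$, $x(v_i^*,\phi)=x(\phi,\phi)=0$. The first equation gives $\phi(u)=\phi(u')$, and then the second gives $\phi(w)=0$, as required.

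Let $G$ be orthogonal. As $A[V_2]\le A_0$, it suffices to show $[V_2,B]=0$. Suppose $b\in B$ moves $v_2$. Then $\Qb$ is a free $\gen b$-module, and $F:=[\Qb,b]=C_{\Qb}(b)\le\Bb$ has order $q^{m-2}$. The maps in $F$ have no common kernel on $V/V_2$. Since $\Bb$ is abelian, $C_{\Bb}(V_2)=F$ and $|\Bb|\le q^{m-1}$. For the same reason $C_A(F)\le A[V_2]$. As $A[V_2]/Z$ is dual to $\Qb$, $|C_A(F)|=q^{m-1}$.

If $b$ centralized $V/V_2$, then $F=\Hom(V/V_2,V_1)$ could not act freely on $a$. So $[V,B]\not\le V_2$. Choose $y$ in the non-trivial group $\Bb\cap\Hom(V/V_2,V_1)$. Then $[A,y]\cap D\ge v_1\cdot(V_2+[V,B])$ has order at least $q^2$, so $|A:A_0|\le q^{m-4}$. Therefore
\[q^{\binom{m-1}2}\le|A:D|\le q^{2m-5},\]
which is false for $m\ge5$.
\end{proof}

\begin{lemma}\label{full}
Put $t=m-2$ in the orthogonal types and $t=m-1$ otherwise. Let $C^+=C_V(B)$. Then $A_0=A[V_t]$ and $\Bb=\Hom(V/C^+,V_t)$. Either $C^+=V_t$, or the type is ${}^2\!D$ and $C^+$ is a hyperplane with $C^+\cap V_{m-1}=V_t$.
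\end{lemma}
\begin{proof}
Put $C=C^+\cap V_{m-1}$ in type ${}^2\!D$, $C=C^+$ otherwise, and $c=\dim C$. By Lemmas \ref{nondeg} and \ref{quad}, $A[C]\le A_0$. So $C\cdot[V,B]\le[a,B,B]\le A([P,B])$, whence $C=[P,B]$. Now $[A_0,B]\le A(C)$ gives $A_0=A[C]$. Also $|\Bb|\le|\Hom(P,C)|$.

\emph{Symplectic and unitary types.} Suppose $a=u\cdot v_j$ with $u\in\gen{v_i}$ and $i<j$. Then $u^2\in A_0$, so $u\in C$ and $a\in A_0$, which is false. Hence $a=u^2$ and $|\Bb|\le|k|^c$. The inequality $|A:A[C]|\le|\Bb|$ forces $c\ge3$.

Suppose $v\notin C+\gen u$. For $0\ne w\in C$, Lemma \ref{ab}(i) gives $w'\in C$ such that $B$ fixes $w\cdot v+w'\cdot u$. That is, $w\cdot[v,b]=w'\cdot[u,b]$ for all $b\in B$. As $[u,B]$ does not lie in a plane, $w'\in\gen w$. So $[v+\lambda_wu,B]\le\gen w$ for some scalar $\lambda_w$. Two independent choices of $w$ give either $v+\lambda_wu\in C$ or $c\le2$. Hence $V=C\oplus\gen u$ and $C=V_{m-1}$. Then $D=A(C)$ and $|\Bb|=|k|^c$, as required.

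\emph{Orthogonal types.} Suppose $c=2$. Commutation pairs $A_0/D$ faithfully with the $\F_q$-span of $\Bb\le\Qb$. As $|A_0:D|=|\Bb|$, $\Bb$ is an $\F_q$-space, of dimension at most $4$. The coset of $x\in A$ is singular precisely when the alternating form $(b,b')\mapsto[x,b,b']\in Z$ on $\Bb$ is degenerate. Its Pfaffian has degree at most $2$ in $x$, and $|A:A_0|\ge q^3$. So the number of singular cosets is even by Chevalley--Warning, contrary to Lemma \ref{ab}(iv).

Thus $c\ge3$. Let $C'/V_2=C_{V/V_2}(B)$ and $s=\dim V/C'$. Then $\Bb\ge[\Qb,B]=\Hom(V/C',V_2)$. Let $F\le\Hom(C'/C^+,V_2)$ be the restriction of $\Bb$ to $C'$, so that $|\Bb|\le q^{cs}|F|$. A $B$-fixed element of $A_0$ has zero image in $C\otimes V/C'$, and then zero image in $C/V_2\otimes C'/C^+$. Moreover the fixed elements of $V_2\otimes C'/C^+$ annihilate $F$. Therefore
\[|\Bb|=|A_0:D|\ge q^{cs}\,|C':C^+|^{c-2}\,|F|.\]
Hence $C'=C^+$ and $\Bb=\Hom(V/C^+,C)$. Free action on $a$ gives $s\le2$. As $\Bb\le\UT(V)$, $C$ is a member of the flag.

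Since $A_0\ne A$, the lemma holds unless $s=2$ and $C^+\ne C$. In that case, restriction to $(C^+)^\perp$ identifies $A/A_0$ with the symmetric forms on a plane, and the singular cosets with the degenerate forms. There are $q^2$ of these, contrary to Lemma \ref{ab}(iv).
\end{proof}

\begin{lemma}\label{finish}
$E=U_\alpha$ for some $\alpha\in\Pi$.
\end{lemma}
\begin{proof}
Let $K=\{\alpha_i:i>t\}$, $X=S_K$ and $V_0=V_t^\perp/V_t$. Then $Q_t/A(V_t)=V_t\otimes V_0$. Write $b\in B\setminus D$ as $b_0x$ with $b_0\in Q_t$ and $x\in C_X(A)$. As $b^2=1$, $x$ lies in $A$ and fixes the image of $b_0$ in $V_t\otimes V_0$. If $x\ne1$, this would make $b_0$ centralize $A$. So $Y\le Q_t$.

Take $w\in R\setminus D$. Since $[w,Y]\le[R,B]\nsg L$, every $w'\in w^L$ is an involution of $Y$ with $[w',Y]\le R$. Work modulo $Q_t\cap Q_1$, noting that $t\ge3$. As $w'$ centralizes $A_0$ and has order $2$, it lies in $A_0$. As it centralizes $B$, it lies in $D$. Thus $w'\in(Q_t\cap Q_1)D$, and so $U_K$ centralizes $\V:=\gen{w^L}D/D$.

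On the other hand $O^2(L)$ acts non-trivially on $\V$. If some $x\in(U_K\cap T)\setminus E$ existed, Lemma \ref{basic}(iv) applied to $M_1=\gen{L,x}$ would give $L\le C_{M_1}(\V)E$. Hence $U_K\le E$. Also $X\cap A\cap E=1$. In the symplectic and unitary types $X\cap A=\Omega_1(X)$, and we are done. If $C^+\ne V_t$, then $N_X(\Bb)=X\cap A$, and again we are done.

There remain the orthogonal types with $Y=Q_t$ and $D=A(V_t)$. These groups are normal in $M$, and $\Mo$ centralizes $D$ and $E/Y$. So $M$ preserves $\V_2:=V_2\otimes V_0$, which consists of the $v\in Y/D$ with $[v,U_K,U_K]=0$. On $\V_2$, $M$ commutes with $e=x_{\alpha_1}(1)$. For $x\in X$ define $\kappa_x:\V_2\to D$ by $\kappa_x(v)=[v,[v,e,x]]$. If $h$ is the bilinear form on $V_0$, then
\[\kappa_x(v_2\otimes u+v_1\otimes u')=h(u,[u,x])\,v_1\cdot v_2.\]
So $\kappa_x$ is additive and vanishes on $\V_2\cap(A_0/D)$. It is zero precisely when $x$ lies in a long root group.

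If $x\in E$, then $\kappa_x$ is $\Mo$-invariant. It is then zero, because the conjugates of $\V_2\cap(A_0/D)$ span $\V_2$. In type ${}^2\!D$ this gives $E\cap X=1$, as required. In type $D_n$, say with $A=Q_n$, it gives $E\cap X\le X_{\alpha_{n-1}}$. If $Q_{n-1}\le E$ we are done. Otherwise $E\cap X=1$ by symmetry, so all involutions of $X$ are conjugate in $M/E$. This is impossible, as $\kappa_x$ vanishes for some of them but not for all.
\end{proof}

\begin{lemma}\label{dcl}
If $A\le E$, then $A\nsg M$ and $[E,\Mo]\not\le A$.
\end{lemma}
\begin{proof}
By Lemma \ref{J}, $T$ fixes each $M$-conjugate of $A$, so $A\nsg M$ by Lemma \ref{basic}(ii). Suppose $[E,\Mo]\le A$. Then $[A,\Mo]\ne0$, so $C_S(A)\le E$. The image $\Eb\le\UT(V)$ commutes with $\Mo$ on $A$, and so $[C_A(E),\Mo]\ne0$ by Thompson's $A\times B$ lemma. We use the following observation.
\begin{quote}
$(*)$ If $\V\le C_A(E)$ is $\Mo$-invariant and $[\V,\Mo]\ne0$, then $\V$ contains an element $y$ with $[y,t]\notin C_A(\Mo)$ for all $t\in T\setminus E$. In particular $C_S(y)=E$.
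\end{quote}
To see this, work modulo $C_A(\Mo)$. If $|\Omega|=2$, take $y$ moved by $\Omega$. Otherwise $\V$ is $M$-invariant, and we take $y=w^g$ with $w\ne0$ fixed by $T$ and $g\notin H$.

Fix such a $y$. Identify the first row of $\UT(V)$ with $V_1^\perp\le V^*$, and let $\Psi$ be its intersection with $\Eb$.

Suppose $\Psi=V_1^\perp$. In the unitary case this gives $y\in Z(S)$, which is absurd. Otherwise $y\in R$, and $[y,t]=v_1\cdot u$ for $1\ne t\in\Omega$. The intersection of the groups $[A,v_1\otimes\psi]$, over $0\ne\psi\in\gen{v_1,u}^\perp$, is the line $\gen{v_1\cdot u}$. This line is $\Mo$-invariant and centralized by $t$, contrary to $(*)$.

So some $a\in T\setminus E$ lies over the first row, and $[A,a]\le R$. If $\Psi$ spans a space of dimension at least $2$, then $[A,\Psi]=R$. Then $a$ centralizes $A/[A,E]$, hence so does $\Mo$, and $[A,\Mo]=0$. Thus $\Psi$ spans at most a line, and every element of $A$ with centralizer $E$ has rank at least $m-2\ge3$. By $(*)$,
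\begin{equation}\label{no}
[y,t]\notin[A,x]\quad\text{for all }t\in T\setminus E\text{ and all transvections }x\in\Eb.
\end{equation}

Suppose $0\ne\psi\in\Psi$, so that $y(\psi)\in V_1$. By Chevalley--Warning, the number of $\phi\in V_1^\perp/\Psi$ with $y(\phi,\phi)=0$ is even. So $E$ fixes a non-zero one. Then $t=v_1\otimes\phi\in T\setminus E$ and $[y,t]=v_1\cdot y(\phi)\in[A,v_1\otimes\psi]$ by \eqref{tv}, contrary to \eqref{no}.

So $\Psi=0$, and $\Eb\ne1$ acts faithfully on $V_1^\perp$. As $\Eb$ fixes $y$, the form $y$ is degenerate on some $V_r^\perp$ with $r\ge1$. For the largest such $r$, its radical is an $E$-fixed line $\gen\psi$. Then $t=v_1\otimes\psi\in T\setminus E$, and $0\ne u:=y(\psi)\in V_r$. The transvection $x=u\otimes\psi\in\UT(V)$ fixes $y$, so it lies in $\Eb$. Now $[y,t]=v_1\cdot u\in[A,x]$, contrary to \eqref{no}.
\end{proof}

\begin{proposition}\label{classical}
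In the symplectic, unitary and orthogonal types, every candidate has $E=U_\alpha$ for some $\alpha\in\Pi$.
\end{proposition}
\begin{proof}
By Lemma \ref{finish}, we may assume $A\le E$ for every choice of $V$. By Lemma \ref{dcl} and Proposition \ref{typeA}, $E/A$ is the radical for a simple root of $S/A$. This proves the result, unless $S/A\cong\UT_{n+1}(k)$ and the root is the last one. In type ${}^2\!D$ that is impossible, as the choices of $A$ generate $Q_n$. In type ${}^2\!A_{2n}$ it gives $Q_n\not\le E$, although $Q_n$ stabilizes the $M$-invariant chain $1<A\le C_E(A)<E$. This contradicts Lemma \ref{basic}(ii).
\end{proof}

\section{Essential Subgroups in Types $E_6$, $E_7$ and $E_8$}

The Coxeter number is $h=12,18,30$ respectively. The quotient $S/Q$ has type $A_5$, $D_6$, $E_7$, and acts on the minuscule module $\V=Q/Z$ of dimension $2(h-2)$. Let $\alpha$ be the simple root of $Q$. The root groups of $Q$ orthogonal to $\alpha$, together with $X_{\theta-\alpha}Z$, form a self-centralizing elementary abelian normal subgroup $\Lambda$ of $S$. The quotient $\Lambda/X_{\theta-\alpha}Z$ is a minuscule module of dimension $9,15,27$, whose projective variety of root vectors has dimension $4,8,16$. So a root element $a\in\Lambda$ satisfies
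\begin{equation}\label{orb}
|a^S|\le q^6,\ q^{10},\ q^{18}\quad\text{respectively}.
\end{equation}

\begin{lemma}\label{Enc}
If $Z\not\le Z(M)$, then $E=U_\alpha$.
\end{lemma}
\begin{proof}
Put $Z_0=Z\cap Z(M)$. Suppose first that $y=z^g\in Q$ for some $z\in Z\setminus Z_0$ and $g\notin H$. Then $E=C_S(y)$ meets $Q$ in a subgroup of index $q$. So a subgroup of $F=(Q\cap E)^g$ whose derived group omits $y$ has index at least $q^{h-3}$ in $F$.

Let $\mu$ be a root of least height $r$ in the support of $y$. The $\mu$-coordinate on $\V$ has a stabilizer of index $q^{r-1}$ in $S$. It extends to a homomorphism on that stabilizer, because $S$ splits over $Q$. Hence $r\ge h-2$. So $y\in X_{\theta-\alpha}Z$ and $E=U_\alpha$.

We may therefore assume $Z^g\cap Q=Z_0$ for all $g\notin H$. Apply Lemma \ref{L} with $A=Q$ and $N=\gen{Z^M}\le Z(E)$, and let $y=z^g$ with $z\in Z\setminus Z_0$. As $y\notin\Lambda$, we have $\Lambda\not\le E$. So we may take $a$ to be a root element of $\Lambda$.

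Since $D=N(D\cap A_0^g)\le A_0N$, we have $[D,A_0]\le Z\cap A_0^g=Z_0$. Hence $[D,Y]\le Z_0$, and similarly $\Phi(D)\le Z_0$. Now $A_0=[a,B](D\cap Q)$ with $[a,B]\le\Lambda$, so $[A_0,A_0]\le Z_0<Z$. Therefore $|Q:A_0|\ge q^{h-2}$.

For an upper bound, consider the map $x\mapsto[x,y]$ on $Q$, a homomorphism modulo $Z$. The group $[Q,y]Z$ is abelian and inverted by $y$. Its involutions therefore lie in $E$, and they generate a subgroup of index at most $q$. So $F_1=\{x\in Q:[x,y]\in D\}$ has index at most $q|\Bb|$ in $Q$.

Put $C_0=[D,E]Z_0$. It is centralized by $O^2(L)$, since $[D,O^2(L)]\le N$ and $[E,O^2(L)]\le Y$. If $[t,y]\in C_0$ for some $t\in A_1\setminus E$, then $L=\gen{t,A_1^g}E$ fixes $yC_0$. Then $\gen{O^2(L),T^g}=M$ fixes $y$, which is false.

Let $C_1/C_0$ be a complement to $[A_1,y]ZC_0/C_0$ in $D/C_0$, and let $F_0=\{x\in Q:[x,y]\in C_1Z\}$. Then $|F_1:F_0|\le|A_1:A_0|\le|[N,a]|$ by Lemma \ref{basic}(v). The map $F_0/A_0\to C_1Z/C_1$ is quadratic over $\F_2$, and its only $E$-fixed zero is the trivial coset. So it has an odd number of zeros, and $|F_0:A_0|\le q^2$ by Chevalley--Warning. Altogether
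\[q^{h-2}\le q^3\,|\Bb|\,|[N,a]|\le q^3|a^B|,\]
contrary to \eqref{orb}.
\end{proof}

\begin{lemma}\label{dE}
If $Z\le Z(M)$, then $Q\le E$, $Q\nsg M$ and $[E,\Mo]\not\le Q$.
\end{lemma}
\begin{proof}
We have $Q\le E$ by Lemma \ref{Q}. A conjugate $Q^g\ne Q$ would be an offender on $\V$. But the modules of dimension $20$, $32$ and $56$ in question are not FF-modules \cite{MS}. So $Q\nsg M$, and $M$ preserves the form on $\V$.

Suppose $[E,\Mo]\le Q$, and work modulo $Q$, so that $\Mo$ commutes with $\Eb$. Let $Z'$ and $Q'$ be the analogues of $Z$ and $Q$ in $S/Q$. Then $\log_q|Q'|=9,17,33$. For $1\ne a\in Z'$, the spaces $\V_1=[\V,a]$ and $\V_0=C_\V(a)$ do not depend on $a$. We have $\dim\V_1=6,8,12$, the group $Q'$ stabilizes the chain $0<\V_1<\V_0<\V$, and $[\V,Q']=\V_0$.

Suppose $Z'\cap\Eb\ne1$. Then $M$ preserves the chain, so $Q'\le\Eb$ by Lemma \ref{basic}(i),(ii). Each root line of $\V/\V_0$ is determined by its annihilator under the pairing $\V/\V_0\times Q'\to\V_0/\V_1$, because the roots of $Q'$ span those of $S/Q$. So $\Mo$ preserves these lines. Thus $M$ preserves a complete flag in $\V/\V_0$, and Lemma \ref{basic}(ii) shows that $\Mo$ centralizes $\V/\V_0$. Then it centralizes $\V$, a contradiction.

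Hence $Z'\cap\Eb=1$. Let $F=Q'\cap\overline T$, and choose $L$ minimal subject to $F\Eb\le L\not\le\overline H$. Fix $1\ne a\in Z'$. A dihedral group $\gen{a,a^g}$ with $g\in L\setminus\overline H$ contains an element $\rho\notin\overline H$ of odd order which is inverted by $a$. As $\Eb$-modules,
\[\V=(W\oplus W^\rho)\perp C_\V(\rho),\qquad W=[\V,\rho,a]\le\V_1.\]

We claim that $Q'\cap\Eb=1$. An element $d\ne1$ of this group centralizes $W$, and hence $[\V,\rho]$. Choose $e\in Q'$ with $de=eda$, and $v,v'\in[\V,\rho]$ with $([v,a],v')\ne0$. Then $(v^{de},v')=(v^e,v')=(v^{ed},v')$, whereas $v^{de}=v^{ed}+[v,a]$. This proves the claim.

For $d\in Q'$ with $d^2=1$, put $f_d(v,v')=([v,d],v')$. This form is symmetric. It vanishes on the diagonal at each root vector $e_\nu$, because $\theta-2\nu$ is not a sum of one or two roots. So it is alternating.

Restrict $f_d$ to $W^\rho$, where $f_a$ is non-degenerate. The entries of $f_d$ have degree at most $2$ in the coordinates of $d$. So the equations $d^2=1$ and $\mathrm{Pf}(f_d)=0$ have total degree at most $2+\dim\V_1<\log_q|Q'|$. They have an even number of solutions, and therefore $\Eb$ fixes a solution $d\ne1$. Thus $d\in F\setminus\Eb$.

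Take an $\Eb$-fixed vector $0\ne v\in W^\rho$ in the radical of $f_d$. Then $[v,d]\in\V_0\cap(W^\rho)^\perp\le C_\V(\rho)$. So the dihedral group $\gen{d,a^\rho}$ fixes $[v,d]$, and fixes $v$ modulo $\gen{[v,d]}$. Its odd part, which is not contained in $\overline H^\rho$, therefore fixes $v$. So does $F^\rho\Eb$. By minimality, $L$ fixes $v$. This contradicts $v\in[\V,\rho]$.
\end{proof}

\begin{theorem}\label{ess}
Let $G$ be as in the Main Theorem. Every essential subgroup of a saturated fusion system on $S$ is $U_\alpha$ for some $\alpha\in\Pi$.
\end{theorem}
\begin{proof}
Propositions \ref{typeA} and \ref{classical} determine the candidates in the classical types. Lemmas \ref{Enc}, \ref{dE} and \ref{basic}(vi) then reduce the candidates in types $E_6$, $E_7$, $E_8$ to those in types $A_5$, $D_6$, $E_7$.
\end{proof}

\section{Automizers}

We first show that automorphisms of a unipotent radical cannot mix its generators. This fails for $\UT_5(2)$.

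Let $K\subseteq\Pi$ be connected with $|K|\le2$, and put $O=U_K$. The \emph{level} of a root is the sum of its coefficients outside $K$. Let $O^{(2)}$ be generated by the root groups of level at least $2$. Then $O/O^{(2)}$ is the direct sum of the \emph{shapes} $\V_\gamma$, $\gamma\in\Pi\setminus K$, where $\V_\gamma$ is spanned by the root groups of level $1$ involving $\gamma$. In type $D_n$, if $\alpha_{n-1},\alpha_n\notin K$, we count $\V_{\alpha_{n-1}}\oplus\V_{\alpha_n}$ as one shape.

Let $r_\gamma$ be the least size of an $O$-class of a root element with non-zero image in $\V_\gamma$. Call $\gamma$ \emph{exceptional} if $n=5$, $|K|=2$, $\gamma$ is not adjacent to $K$, and $\gamma=\alpha_1$ (or $\gamma=\alpha_5$ in type $A_5$). One checks from the commutator formulas that then $r_\delta<r_\gamma$ for all $\delta$ adjacent to $K$.

\begin{lemma}\label{class}
Let $u\in O$ have a non-zero component in $\V_\gamma$. Then $|u^O|\ge r_\gamma$. If $\gamma$ is not exceptional, the inequality is strict whenever, for another shape $\beta$, either $u$ has a non-zero component in $\V_\beta$, or $|K|=1$ and $u\notin U_{K\cup\{\beta\}}$.
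\end{lemma}
\begin{proof}
Order the roots so that the leading root $\gamma'$ of $u$ lies in $\V_\gamma$. Under the extra hypothesis, we can arrange that the next root $\beta'$ of $u$ is supported on $K\cup\{\beta\}$. Now $|u^O|$ is the product, over all roots $\nu$, of the number of leading coefficients at $\nu$ of commutators $[u,x]$, $x\in O$, zero included. The leading term of $u$ alone contributes at least $r_\gamma$. For strictness it suffices to find a root $\mu$ of $O$ such that commutation of $X_\mu$ with the $\beta'$-term of $u$ has leading root $\beta'+\mu$, while neither $\gamma'+\mu$ nor $\beta'+\mu-\gamma'$ is a root.

In type $E$, the roots $\mu$ with $(\mu,\beta')=-1$ form $h-2$ pairs $\{\mu,-\beta'-\mu\}$. The levels in a pair sum to $-1$, and at most two pairs contain a root of level $0$. Every other pair contains a root of $O$. If $(\beta',\gamma')=-1$, any such root other than $\gamma'$ will do. If $(\beta',\gamma')=0$, we take one orthogonal to $\gamma'$. At least four pairs are orthogonal to $\gamma'$, since $\gamma'^\perp$ has type $A_5$, $D_6$ or $E_7$.

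In the classical types, write roots as pairs of positions in $1,\dots,n+1$ or in $1,\dots,n,0,-n,\dots,-1$, and let $\beta'=(p,p')$. The set $K$ divides the positions into blocks. Let $s\ne0$ be such that $\pm s$ occurs in neither $\beta'$ nor $\gamma'$. If the block of $s$ precedes that of $p$, take $\mu=(s,p)$. If it follows that of $p'$, take $\mu=(p',s)$. As $n\ge5$, such an $s$ exists unless $\gamma$ is exceptional.
\end{proof}

\begin{lemma}\label{shape}
$O^{(2)}$ is characteristic in $O$, and $\Aut(O)$ permutes the shapes if $|K|\le1$. Let $\Gamma\le\Aut(O)$ be generated by conjugates of $\Aut_S(O)$. Then $\Gamma$ normalizes $\V_\gamma$ for each $\gamma$ adjacent to $K$. If $K=\{\alpha\}$, it normalizes every $\V_\gamma$ and every $U_{\{\alpha,\beta\}}$.
\end{lemma}
\begin{proof}
Outside type $C_n$, $O^{(2)}=\Phi(O)$. In type $C_n$ it is generated by $\Phi(O)$ and long root elements whose class sizes are less than every $r_\gamma$. So it is characteristic by Lemma \ref{class}.

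Let $\mathcal X_\gamma$ be the set of non-zero vectors of $\V_\gamma$ which lift to elements of class size $r_\gamma$. It spans $\V_\gamma$. It is not a union of two non-empty sets with independent spans, except possibly when $\gamma=\alpha_n$ in type $C_n$; and there $r_\gamma$ is smaller than for any other shape.

Let $\varphi\in\Aut(O)$, and let $r$ be less than the value at any exceptional shape. Suppose inductively that $\varphi$ permutes the shapes with $r_\gamma<r$. If $r_\gamma=r$ and $x\in\mathcal X_\gamma$, then $x\varphi$ has a non-zero component in some $\V_\beta$ with $r_\beta\ge r$. By Lemma \ref{class}, $r_\beta=r$ and $x\varphi\in\mathcal X_\beta$. So $\varphi$ permutes the shapes with $r_\gamma=r$.

As $S$ fixes each of these shapes, so does $\Gamma$. In type $D_n$, $\Gamma$ also fixes the two halves of the merged shape, since it normalizes $Q_{n-1}$ and $Q_n$ by Lemma \ref{J}. Finally let $K=\{\alpha\}$. Either $U_{\{\alpha,\beta\}}$ is the preimage of $\bigoplus_{\gamma\ne\beta}\V_\gamma$, or it is the normal closure in $O$ of root elements of class size $r_\gamma$ in the shapes $\gamma\ne\beta$. In the latter case Lemma \ref{class} applies to their images.
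\end{proof}

Now fix $\fs$, and let $\Pi_0=\{\alpha:U_\alpha\text{ is essential}\}$. Taking $K=\emptyset$, the odd order group $\Out_\fs(S)$ permutes the shapes and preserves adjacency, so it fixes each shape. As it permutes the essential subgroups, it fixes each of them too.

Put $P_\emptyset=\Aut_{\mathcal L}(S)$, and $P_\alpha=\Aut_{\mathcal L}(U_\alpha)$ for $\alpha\in\Pi_0$. Then $P_\emptyset=N_{P_\alpha}(S)$. For $K=\{\alpha,\beta\}\subseteq\Pi_0$, Lemma \ref{shape} allows us to define $P_K=\gen{P_\alpha,P_\beta}\le\Aut_{\mathcal L}(U_K)$. Note that $O^{2'}(P_K)$ centralizes every invariant section centralized by $S$.

\begin{lemma}\label{tail}
Suppose $G$ is not simply laced, and $K\subseteq\Pi_0$ consists of the last one or two simple roots. Put $t=n-|K|$ and identify $\V_{\alpha_t}$ with $V_t^\perp/V_t$. Then $O^{2'}(P_K)$ preserves the sesquilinear form $h$ on this space. In type ${}^2\!D$ it preserves a quadratic form of minus type.
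\end{lemma}
\begin{proof}
By Lemma \ref{shape} for single roots, $O^{2'}(P_K)$ fixes the $\alpha_i$-coordinates for $i<t$. So it fixes each $x_{\alpha_{t-1}}(\lambda)$ modulo $\V_{\alpha_t}$. For $v,v'\in\V_{\alpha_t}$, the triple commutators $[x_{\alpha_{t-1}}(\lambda),v,v']$ span an invariant section centralized by $S$, and their leading coefficients are $\lambda h(v,v')$. So $h$ is invariant.

In type ${}^2\!D$, $S$ fixes a point of the affine space of quadratic forms with polar form $h$. By averaging, so does $O^{2'}(P_K)$. All $S$-invariant forms of this kind have minus type.
\end{proof}

\begin{proposition}\label{rank2}
Let $K\subseteq\Pi_0$ with $|K|\le2$. The chamber system $P_K/P_\emptyset$ is a building with the same type and parameters as the residue of type $K$ for $G$, and $O_2(P_K)=U_K$. For $\alpha\in\Pi_0$, $S/U_\alpha$ acts regularly on the non-trivial cosets of $P_\emptyset$ in $P_\alpha$.
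\end{proposition}
\begin{proof}
\emph{Rank one.} Let $\Gamma=O^{2'}(P_\alpha/U_\alpha)$. If Lemma \ref{tail} applies, then $\Gamma$ is faithful on $\V_{\alpha_{n-1}}$, since $S$ centralizes the other factors of $U_\alpha/\Phi(U_\alpha)$. So $\Gamma$ embeds in $\SL_2(q)$, $\mathrm{SU}_3(q)$ or $\Omega_4^-(q)$. It contains a Sylow $2$-subgroup which it does not normalize, so it is the whole group.

Otherwise choose $\gamma$ joined to $\alpha$ by a single bond, so that $|\V_\gamma|=|X_\alpha|^2$. Let $N=C_\Gamma(\V_\gamma)$, a group of odd order. Outside types $C_n$ and ${}^2\!A_{2n-1}$, commutation pairs each other adjacent shape faithfully with $\V_\gamma$, into a section centralized by $S$. So $N=1$. In those two types, the same argument shows that $N$ centralizes $U_\alpha/A\Phi(U_\alpha)$. By Theorem \ref{ess} and Lemma \ref{dcl}, the preimage of $NX_\alpha$ then has no essential subgroups. So $N$ centralizes $X_\alpha$, and $N\le Z(\Gamma)$. Theorem \ref{henke} gives $\Gamma/N\cong\SL_2(|X_\alpha|)$, acting naturally on $\V_\gamma$.

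Now let $K=\{\alpha,\beta\}$. By Theorem \ref{ess}, a group between $S$ and $P_K$ has no essential subgroups other than $U_\alpha$ and $U_\beta$. So it is generated by its intersections with $P_\alpha$ and $P_\beta$.

\emph{No bond.} Work modulo $U_K$, where $S=X_\alpha\times X_\beta$. Call an involution of $S$ \emph{mixed} if it lies in neither factor. By Alperin's theorem, both factors are strongly closed, and a mixed involution lies in a unique Sylow $2$-subgroup. Let $t$ and $t'$ be conjugates of involutions of $X_\alpha$ and $X_\beta$ respectively. They are not conjugate, and the involutions of $S$ commute. So $\gen{t,t'}$ centralizes a conjugate of a mixed involution, and hence $[t,t']=1$. Therefore $P_\alpha P_\beta=P_\beta P_\alpha$, as required.

\emph{Double bond.} By Lemma \ref{tail}, $O^{2'}(P_K)$ maps into the classical group of rank two on $\V_{\alpha_{n-2}}$, with kernel of odd order modulo $U_K$. By the rank one case, the image contains $O^{2'}$ of both minimal parabolic subgroups, so it is the whole group. The product of the kernel with $S$ has no essential subgroups, so the kernel lies in $P_\emptyset$.

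\emph{Single bond.} Let $\delta\notin K$ be joined by a single bond to a node of $K$, say $\beta$. Then $\V=\V_\delta$ is $3$-dimensional over a field of order $\kappa=|X_\alpha|$, with $S$-invariant flag $\V_1<\V_2$. We have $U_\alpha/U_K=\Hom(\V/\V_2,\V_2)$ and $U_\beta/U_K=\Hom(\V/\V_1,\V_1)$. So, by the rank one case, $P_\alpha$ and $P_\beta$ are transitive on the non-zero vectors of $\V_2$ and $\V/\V_1$ respectively.

It follows that $\V_1$ and $\V_2$ have stabilizers $P_\beta$ and $P_\alpha$, and that $C_{P_K}(v)\le P_\beta$ for $0\ne v\in\V_1$. Hence distinct conjugates of $\V_1$ meet trivially, $\V_2$ is the union of $\kappa+1$ of them, and the $P_\beta$-conjugates of $\V_2$ partition $\V/\V_1$. So the conjugates of $\V_1$ and $\V_2$ form a projective plane of order $\kappa$.
\end{proof}

In the last case $P_K$ is $2$-transitive on points. By the Ostrom--Wagner theorem \cite{OW}, $O^{2'}(P_K/U_K)$ is then a perfect central extension of $\mathrm{PSL}_3(\kappa)$.

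\section{Proof of the Main Theorem}

Let $W$ be the Weyl group of $\Pi_0$. All balanced products below are over $P_\emptyset$ unless indicated. For a reduced word $f=(\beta_1,\dots,\beta_r)$ for $w\in W$, put
\[\Sigma_f=(P_{\beta_1}\setminus P_\emptyset)\times_{P_\emptyset}\dots\times_{P_\emptyset}(P_{\beta_r}\setminus P_\emptyset).\]
Then $\Sigma_f/P_\emptyset$ has $q_w:=\prod|X_{\beta_i}|$ elements, which we regard as galleries. For $x=(g_1,\dots,g_r)$, the stabilizer $S_x$ of $xP_\emptyset$ in $S$ consists of the $s$ with $s^{g_1\cdots g_i}\in S$ for all $i$. By Proposition \ref{rank2}, a braid move $f\to f'$ induces an isomorphism of bisets $\Sigma_f\to\Sigma_{f'}$.

For $K\subseteq\Pi_0$, let $O_K$ be the largest subgroup of $\bigcap_{\alpha\in K}U_\alpha$ normalized by all $P_\alpha$, $\alpha\in K$.

\begin{lemma}\label{slide}
If $x$ has the type of the longest element $w$ of $W_K$, then $S_x\le O_K$. In particular $|S:O_K|\le q_w=|S_K|$.
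\end{lemma}
\begin{proof}
Let $\alpha\in K$. After braid moves, $x$ begins in $P_\alpha$, so $S_x\le U_\alpha$. After other moves, $x=(x',g')$ with $x'$ of type $s_\alpha w$. For $g\in P_\alpha\setminus P_\emptyset$, the element $(g^{-1},x')$ again has type $w$, and its stabilizer contains $S_x^g$. So the group generated by all the $S_x$ is normalized by each $P_\alpha$.
\end{proof}

\begin{proposition}\label{rank3}
Let $K\subseteq\Pi_0$ with $|K|=3$. Then $O_K$ is centric, and for $P_K=\gen{P_\alpha:\alpha\in K}\le\Aut_{\mathcal L}(O_K)$, the chamber system $P_K/P_\emptyset$ is a building of type $K$.
\end{proposition}
\begin{proof}
We first show $O_K\cap S_K=1$. By Proposition \ref{rank2}, $O_K\le U_J$ for every $J\subset K$ of size $2$. This suffices if $K$ is disconnected. So let $K$ be a path $\alpha,\beta,\delta$, with $J=\{\alpha,\beta\}$ of type $A_2$. An element $1\ne x\in O_K\cap S_K$ has a non-zero image in the shape $\V_\delta$ of $U_J$, or else in the level $2$ section $[\V_\delta,\V_\delta]$. This image generates a $P_J$-submodule $\V$ lying in the image of $U_{\{\beta,\delta\}}$.

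In type $A_3$ this is impossible, as $\V_\delta$ is irreducible. Otherwise $K$ consists of the last three nodes, and $\V$ lies in the first row of a module of vectors or of forms on $k^3$. Thus either $S/U_J$ is not faithful on $\V$, or $|\V|<|k|^3$. So the quasisimple group $O^{2'}(P_J/U_J)$ centralizes $\V$. Then the annihilator of $x$ under commutation is a proper non-zero submodule of the irreducible module $\V_{\alpha_{n-3}}$, a contradiction.

By Lemma \ref{slide}, $S=O_K\rtimes S_K$, and $S$ is transitive on $\Sigma_f/P_\emptyset$ for every reduced word $f$ in $K$. For each of the at least two roots $\delta\in\Pi\setminus K$, $O_K$ contains an element whose only non-zero simple coordinate is at $\delta$. Taking commutators along paths in the diagram shows that $C_S(O_K)\le U_\alpha$ for all $\alpha\in K$. So $C_S(O_K)=C_{U_\alpha}(O_K)$ is normalized by each $P_\alpha$, and it lies in $O_K$. Being normal in $S$, $O_K$ is therefore $\fs$-centric.

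By transitivity, the image of $\Sigma_f$ in $P_K$ is a single double coset $C(w)$, depending only on $w$. For a simple reflection $s$, we have $C(s)C(w)=C(sw)$ if $sw$ is longer than $w$, and $C(s)C(w)\subseteq C(w)\cup C(sw)$ otherwise.

These double cosets are distinct. Indeed, suppose $C(w)=C(w')$, with $w$ no longer than $w'$. If $w=1$, then $w'=1$ by comparing sizes. Otherwise choose $s$ with $sw$ shorter than $w$. Then $C(sw)$ equals $C(w')$ or $C(sw')$, and induction gives $w=w'$. So the $C(w)$ define a Weyl distance on $P_K/P_\emptyset$, making it a building.
\end{proof}

\begin{proposition}\label{glue}
There is a finite group $G^*$, generated by the $P_\alpha$ with $\alpha\in\Pi_0$, such that $G^*/P_\emptyset$ is a building of type $\Pi_0$ and $\fs=\fs_S(G^*)$.
\end{proposition}
\begin{proof}
By a theorem of Tits \cite[Theorem 2.17]{Ron}, every closed sequence of braid moves decomposes into inessential ones and ones taking place in a residue of rank $3$. In rank at most $3$, $\Sigma_f$ embeds in $P_K$ by Propositions \ref{rank2} and \ref{rank3}. So every closed sequence induces the identity on $\Sigma_f$. We obtain bisets $\Sigma_w$, with associative identifications $\Sigma_u\times_{P_\emptyset}\Sigma_v=\Sigma_{uv}$ whenever lengths add.

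Let $\Sigma=\bigsqcup_{w\in W}\Sigma_w$. It is the disjoint union of the sets $P_\alpha\times_{P_\emptyset}\Sigma_w$ with $s_\alpha w$ longer than $w$. So $P_\alpha$ acts on $\Sigma$ on the left, and similarly on the right.

We claim that the left action of $P_\alpha$ commutes with the right action of $P_\beta$. Let $w$ be minimal in $\gen{s_\alpha}w\gen{s_\beta}$. If $s_\alpha w\ne ws_\beta$, the corresponding part of $\Sigma$ is $P_\alpha\times_{P_\emptyset}\Sigma_w\times_{P_\emptyset}P_\beta$, and the claim is clear. It is also clear if $w=1$ and $\alpha=\beta$.

Suppose then that $s_\alpha w=ws_\beta$ and $w\ne1$. Choose $\gamma$ with $s_\gamma w$ shorter than $w$. As in \cite{Deo}, we have a reduced factorization $w=w_1w_2$, where $s_\alpha w_1$ is the longest element of $\gen{s_\alpha,s_\gamma}$. Then $s_\alpha w_1=w_1s_\delta$ and $s_\delta w_2=w_2s_\beta$ for some $\delta\in\{\alpha,\gamma\}$. Compatibly with both actions,
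\[\Sigma_w\sqcup\Sigma_{s_\alpha w}=(\Sigma_{w_1}\sqcup\Sigma_{s_\alpha w_1})\times_{P_\delta}(\Sigma_{w_2}\sqcup\Sigma_{s_\delta w_2}).\]
The first factor is a $(P_\alpha,P_\delta)$-biset inside $P_{\{\alpha,\gamma\}}$, and the second is a $(P_\delta,P_\beta)$-biset by induction. This proves the claim.

The left actions generate a transitive group $G^*$ on $\Sigma$ whose centralizer is transitive. So $G^*$ is regular, and we identify it with $\Sigma$. The sets $\Sigma_w$ define a Weyl distance, so $G^*/P_\emptyset$ is a building. The index $|G^*:P_\emptyset|=\sum_wq_w$ is odd, so $S\in\mathrm{Syl}_2(G^*)$.

Alperin's theorem gives $\fs\subseteq\fs_S(G^*)$. Conversely, let $F\le S$ and $x\in\Sigma$ with $F^x\le S$. Then $F\le S_x$, so conjugation by $x$ on $F$ is a composite of conjugations in the groups $P_\alpha$ between subgroups of $S$. Hence it lies in $\fs$.
\end{proof}

(If $\Pi_0=\emptyset$, then $G^*=P_\emptyset$.)

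\begin{proof}[Proof of the Main Theorem]
Parts (i) and (ii) are Theorem \ref{ess} and Proposition \ref{glue}. If $\Pi_0\ne\Pi$, then $O_{\Pi_0}\nsg G^*$ is non-trivial by Lemma \ref{slide}, so $O_2(\fs)\ne1$.

Suppose $\Pi_0=\Pi$. A finite thick irreducible building of rank at least $3$ is that of a simple group of Lie type \cite{Ti74}. Here the diagram and parameters are those of $G$, so this group is isomorphic to $G$. In rank at least $5$, every chamber-transitive group of automorphisms of the building contains it \cite{Sei}.

Comparing orders, the kernel of the action of $G^*$ has odd order. It is normal in $P_\emptyset$, and $C_{P_\emptyset}(S)\le S$, so it is trivial. Hence $G\le G^*\le\Aut(G)$ with odd index. Finally, $O_2(\fs)$ is normalized by every $P_\alpha$, so $O_2(\fs)\le O_2(G^*)=1$.
\end{proof}

\end{document}
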